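\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{teo}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{quest}[lemma]{Question}
\newtheorem{rem}[lemma]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\vol}{{\rm vol}}
\newcommand{\sgn}{{\rm sgn}}
\newcommand{\PSL}{{\rm PSL}}
\newcommand{\PGL}{{\rm PGL}}
\newcommand{\ifsv}[1]{\|#1\|^{\Z,\calF}}
\newcommand{\stab}[1]{\|#1\|^{\Z}_\infty}
\newcommand{\vare}{\varepsilon}
\newcommand{\Nbar}{\overline{N}}

\title[Integral foliated simplicial volume of products of surfaces]{Integral foliated simplicial volume \\ of products of surfaces}
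\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The integral foliated simplicial volume of a closed manifold is an upper bound for its simplicial volume. The two invariants agree on aspherical manifolds of dimension two and three, and they differ on hyperbolic manifolds of every higher dimension, because there the regular ideal simplex does not tile.

We compute the integral foliated simplicial volume of every closed manifold $M$ covered by $\HH^2\times\HH^2$, and in particular of every product of two hyperbolic surfaces. It equals the simplicial volume $\|M\|=6\chi(M)$. The reason is that in $\HH^2\times\HH^2$ the extremal ideal simplices do fit together, six around each triangle, in a pattern invariant under the Hilbert modular group of $\Q(\sqrt5)$.

The same pattern yields closed aspherical $4$-manifolds whose stable integral simplicial volume is positive and equal to their simplicial volume.
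\end{abstract}

\maketitle

\section*{Introduction}

Gromov's \emph{simplicial volume} $\|M\|$ of a closed oriented manifold is the infimum of the $\ell^1$-norms of its real fundamental cycles \cite{Gro}. With integer coefficients one gets the \emph{integral simplicial volume} $\|M\|^\Z$, which is not multiplicative under finite coverings. There are two standard ways to repair this. The \emph{stable integral simplicial volume} $\stab M$ is the infimum of $\|M'\|^\Z/d$ over all coverings $M'\to M$ of finite degree $d$. The \emph{integral foliated simplicial volume} $\ifsv M$, proposed by Gromov \cite{Gro3} and developed by Schmidt \cite{Schmidt}, allows integer coefficients that vary over a probability space on which $\pi_1(M)$ acts. One always has
\begin{equation}\label{chain:eq}
\|M\|\leqslant \ifsv M\leqslant \stab M.
\end{equation}
The middle term bounds the $L^2$-Betti numbers of $M$ up to a dimensional constant \cite{Schmidt}, and this is the main reason for comparing it with $\|M\|$.

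For aspherical manifolds of dimension two and three, both inequalities in \eqref{chain:eq} are equalities \cite{LP, FLPS, FLMQ}. In higher dimensions there are several vanishing theorems for $\ifsv M$, see for instance \cite{FLPS, LMS}. On the other hand, Francaviglia, Frigerio and Martelli \cite{FFM} proved that $\|M\|/\stab M$ is bounded away from $1$ on the closed hyperbolic manifolds of each dimension $n\geqslant4$. Frigerio, L\"oh, Pagliantini and Sauer \cite{FLPS} extended this gap to $\ifsv M$. As far as we know, no positive value of $\ifsv M$ has been computed for an aspherical manifold of dimension at least four.

The natural candidates are the closed manifolds covered by $\HH^2\times\HH^2$, whose simplicial volume $\|M\|=6\chi(M)$ was determined by Bucher-Karlsson \cite{Bucher}.

\begin{quest}\label{main:quest}
What is the integral foliated simplicial volume of a product of two hyperbolic surfaces? Is it larger than the simplicial volume?
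\end{quest}

The product inequality of \cite{Schmidt} places the answer between $6\chi$ and $24\chi$. One might expect a gap, as for hyperbolic $4$-manifolds. Indeed, the obvious source of integral cycles is a triangulation of the product of an $m$-gon and an $n$-gon \cite{BDDS}. Such a triangulation needs asymptotically at least $3mn$ simplices \cite{Bucher2}, twice as many as equality would allow. Nevertheless there is no gap.

\begin{teo}\label{main:teo}
Let $M$ be a closed connected oriented manifold covered by $\HH^2\times\HH^2$. Then
$$\ifsv M=\|M\|=6\chi(M).$$
In particular $\ifsv{\Sigma_g\times\Sigma_h}=24(g-1)(h-1)$ for closed oriented surfaces of genus $g,h\geqslant2$.
\end{teo}

Our starting point is the key idea of \cite{FFM}. An integral cycle can match the simplicial volume only if nearly all its simplices are nearly extremal, so the matter is decided by whether extremal simplices close up around a face of codimension two. Regular ideal simplices fail this test in $\HH^n$ for $n\geqslant4$. They pass it in $\HH^3$, where they assemble into the figure-eight knot complement.

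In $\HH^2\times\HH^2$ we call an ideal simplex \emph{extremal} if the volume cocycle $\Theta$ of Subsection \ref{cocycle:sub} takes its largest value $\frac23$ on it. These simplices pass the test, and the part of the figure-eight knot complement is played by a Hilbert modular surface. Let $\calO$ be the ring of integers of $\Q(\sqrt5)$. Throughout the paper, $\Lambda$ is a torsion-free subgroup of finite index in $\PSL_2(\calO)$, and $\Nbar$ is the compact core of $N=\Lambda\backslash(\HH^2\times\HH^2)$.

\begin{teo}\label{farey:teo}
The manifold $N$ carries an integral ideal cycle $z$ made of exactly $6\chi(N)$ simplices. All of them are extremal, and $\pi^2\Theta(z)=\vol(N)$.
\end{teo}

We deduce Theorem \ref{main:teo} by transporting $z$ from $N$ to $M$. Transport between two cocompact lattices is the method of L\"oh and Pagliantini \cite{LP}, and it goes back to Thurston's smearing \cite{Thurston}. Here $N$ has cusps, and we must fill them at a negligible cost. We do so by unwrapping them in a large finite covering, much as the JSJ tori are unwrapped in \cite{FFM}.

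For the manifold $N$ itself, finite coverings suffice.

\begin{teo}\label{stable:teo}
We have $\stab{\Nbar,\partial\Nbar}=\|\Nbar,\partial\Nbar\|=6\chi(N)$. The double $DN$ of $\Nbar$ is a closed aspherical $4$-manifold with
$$\stab{DN}=\|DN\|=6\chi(DN)>0.$$
\end{teo}

The value of the simplicial volume of Hilbert modular surfaces is due to L\"oh and Sauer \cite{LS}. The new part of Theorem \ref{stable:teo} is its approximation by integral cycles. We know of no earlier closed aspherical manifold of dimension at least four with $\stab M=\|M\|>0$. We do not determine $\stab M$ when $M$ is a product of surfaces, see Question \ref{stable:quest}.

\subsection*{Structure of the paper}
Section \ref{prel:sec} fixes the notation and describes the volume cocycle. Theorem \ref{farey:teo} is proved in Section \ref{farey:sec}. In Section \ref{lift:sec} we lift ideal cycles to relative cycles. These are used in Section \ref{closed:sec} to prove Theorem \ref{main:teo} and in Section \ref{cover:sec} to prove Theorem \ref{stable:teo}. Section \ref{final:sec} discusses what remains open.

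\section{Preliminaries}\label{prel:sec}

We write $X=\HH^2\times\HH^2$, with curvature $-1$ in each factor, and $G=\PSL_2(\R)\times\PSL_2(\R)$. A finite-volume manifold covered by $X$ has Euler characteristic $\vol/4\pi^2$.

\subsection{Integral foliated simplicial volume}
Let $M$ be a closed connected oriented $n$-manifold with fundamental group $\Gamma$. A \emph{standard $\Gamma$-space} is a standard Borel probability space $\Omega$ with a measure-preserving action of $\Gamma$. An element of $L^\infty(\Omega;\Z)\otimes_\Gamma C_n(\widetilde M;\Z)$ is a finite sum $\sum f_j\otimes\sigma_j$, with the singular simplices $\sigma_j$ in distinct orbits, and its norm is $\sum\int|f_j|$. It is a \emph{fundamental cycle} if it is a cycle homologous to $1\otimes c_M$, where $c_M$ is a lift of an integral fundamental cycle of $M$. The number $\ifsv M$ is the infimum of the norms of all fundamental cycles, over all $\Omega$.

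We use two facts from \cite{Schmidt, LP}: the inequalities \eqref{chain:eq}, and the multiplicativity of $\ifsv M$ under finite coverings.

\subsection{Oriented chains}
For a non-empty set $V$, let $O_*(V)$ be the oriented chain complex of the full simplex on $V$. Thus $O_p(V)$ is generated by symbols $[v_0,\ldots,v_p]$, which are alternating and vanish if a vertex is repeated. This complex is a resolution of $\Z$. We denote the $\ell^1$-norm by $|\cdot|$. Every map $f$ of sets induces a chain map $f_*$ that does not increase the norm.

If a group $H$ acts on $V$, we denote the coinvariants by $O_*(V)_H$. Two chains are \emph{equal modulo $H$} if they have the same image there. If all subsets of $V$ with $p+1$ elements have trivial stabilizer, then $O_p(V)$ is a free $\Z H$-module, and $O_p(V)_H$ has an $\ell^1$-norm given by the basis of orbits. This holds for every $p$ when $H$ is torsion-free and acts freely on $V$.

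\subsection{The volume cocycle}\label{cocycle:sub}
For three points of $\overline{\HH^2}$, let $a$ be the signed area of the geodesic triangle they span, divided by $\pi$. This is an alternating invariant cocycle with $|a|\leqslant1$, and it is continuous at every triple of distinct ideal points. In the upper half-plane, $a(\infty,x,y)=\sgn(y-x)$ for $x,y\in\R$.

Given five points of $\overline{\HH^2}\times\overline{\HH^2}$, let $a_{ijk}$ and $b_{ijk}$ be the values of $a$ on their first and second coordinates. We set
\begin{equation}\label{theta:eq}
\Theta=\tfrac16\big(a_{012}b_{034}-a_{013}b_{024}+a_{014}b_{023}+a_{023}b_{014}-a_{024}b_{013}+a_{034}b_{012}\big).
\end{equation}
By the cocycle identity, $a_{ijk}$ and $b_{ijk}$ are the integrals of two constant $2$-forms over the triangles of the standard $4$-simplex. Then \eqref{theta:eq} is the integral of the wedge product of these forms, so $\Theta$ is alternating. Averaging \eqref{theta:eq} over the five choices of the base vertex shows that $\Theta$ is the alternation of the cup product $a\cup b$. This is the cocycle studied in \cite{Bucher}.

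Hence $\Theta$ is a $G$-invariant cocycle with $|\Theta|\leqslant1$. Let $M=\Gamma\backslash X$ be a closed manifold with $\Gamma<G$. Evaluating $\pi^2\Theta$ on the vertices of lifted singular simplices gives a cocycle on $M$. It represents the product of the two area forms, that is, the volume form.

\subsection{Measured cycles}\label{measured:sub}
Let $M=\Gamma\backslash X$ be as above. Fix $o\in X$, and let $\Omega$ be a standard $\Gamma$-space. A \emph{measured chain} is an element of $L^1(\Omega;\Z)\otimes_\Gamma O_p(\Gamma o)$. Equivalently, it is an equivariant family
$$c(\omega)=\sum_\tau c_\tau(\omega)\,\tau,\qquad \omega\in\Omega,$$
of infinite oriented chains on $\Gamma o$, with integrable integer coefficients, supported on finitely many $\Gamma$-orbits of simplices. We put
$$|c|=\sum_\tau\int_\Omega|c_\tau|,\qquad \Theta(c)=\sum_\tau\Theta(\tau)\int_\Omega c_\tau\quad(p=4),$$
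where now $\tau$ runs over representatives of the orbits.

\begin{lemma}\label{measured:lemma}
Suppose that $\Omega$ is ergodic, and let $c$ be a measured $4$-cycle. Then $d=\pi^2\Theta(c)/\vol(M)$ is an integer. If $d=1$, then $\ifsv M\leqslant|c|$.
\end{lemma}
\begin{proof}
The space $\Omega'=\Omega\times[0,1]^{\Gamma}$ is ergodic, since the Bernoulli shift is mixing. Almost every point of $\Omega'$ determines a total order on $\Gamma o$, equivariantly. Write each simplex of $c$ with its vertices in increasing order, and replace it with the straight singular simplex on these vertices. Both operations commute with the boundary. We get a cycle
$$c'\in L^1(\Omega';\Z)\otimes_\Gamma C_4(X;\Z)$$
with the same norm and the same value of $\Theta$.

Poincar\'e duality with local coefficients gives
$$H_4\big(M;L^1(\Omega';\Z)\big)\cong L^1(\Omega';\Z)^\Gamma=\Z.$$
So $c'=d'\otimes c_M+\partial e$ for some integer $d'$ and some chain $e$. Integrating the coefficients and evaluating $\pi^2\Theta$, we find $d'=d$.

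If $d=1$, truncate the finitely many coefficients of $e$. This gives chains $e_k$ with bounded coefficients such that $e_k\to e$ in norm. The norms of the fundamental cycles $1\otimes c_M+\partial e_k$ converge to $|c|$.
\end{proof}

\subsection{Hilbert modular surfaces}
We refer to \cite{vdG} for the following facts. Let $\varphi=\frac{1+\sqrt5}2$. The ring $\calO=\Z[\varphi]$ is a principal ideal domain whose units are the numbers $\pm\varphi^k$. Let $x\mapsto x'$ be the Galois conjugation of $K=\Q(\sqrt5)$. The map $g\mapsto(g,g')$ embeds $\PSL_2(\calO)$ in $G$ as an irreducible lattice. By Siegel's formula its covolume in $X$ is $8\pi^2\zeta_K(-1)$, and $\zeta_K(-1)=\frac1{30}$. If $\Lambda$ has index $m$ in $\PSL_2(\calO)$, we therefore have
\begin{equation}\label{siegel:eq}
\vol(N)=\frac{4\pi^2m}{15},\qquad \chi(N)=\frac m{15}.
\end{equation}

The set of \emph{cusps} is $\calC=K\cup\{\infty\}$. We identify $\xi\in\calC$ with $(\xi,\xi')\in\partial\HH^2\times\partial\HH^2$. Distinct cusps differ in both coordinates. The group $\Lambda$ has finitely many orbits on $\calC$, and each stabilizer $\Lambda_\xi$ is solvable. If $\xi$ is moved to $\infty$ by an element of $\PSL_2(K)$, then $\Lambda_\xi$ acts by maps
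\begin{equation}\label{stab:eq}
(z_1,z_2)\longmapsto\big(\epsilon^2z_1+\beta,\ \epsilon^{-2}z_2+\beta'\big),
\end{equation}
where $\epsilon$ is a unit. Writing $z_j=x_j+iy_j$, these maps preserve the horospheres $\{y_1y_2={\rm const}\}$.

Removing from $X$ an invariant family of open horoballs with disjoint closures leaves a contractible manifold $W$, with $\Nbar=\Lambda\backslash W$ compact. The components of $\partial W$ are horospheres $H_\xi$, one for each cusp, and they are contractible.

Three distinct cusps have finite, hence trivial, stabilizer in $\Lambda$. So $O_p(\calC)$ is a free $\Z\Lambda$-module for $p\geqslant2$.

\begin{defn}
An \emph{ideal cycle} on $N$ is a cycle in $O_4(\calC)_\Lambda$.
\end{defn}

For $\xi_1,\ldots,\xi_4\in K$, put $s_{ij}=\sgn(\xi_j-\xi_i)$ and $s'_{ij}=\sgn(\xi_j'-\xi_i')$. Formula \eqref{theta:eq} becomes
\begin{equation}\label{signs:eq}
6\,\Theta(\infty,\xi_1,\ldots,\xi_4)=s_{12}s'_{34}-s_{13}s'_{24}+s_{14}s'_{23}+s_{23}s'_{14}-s_{24}s'_{13}+s_{34}s'_{12}.
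\end{equation}
The next lemma is a special case of the computation in \cite{Bucher}.

\begin{lemma}\label{bound:lemma}
We have $|\Theta|\leqslant\frac23$ on $\calC^5$.
\end{lemma}
\begin{proof}
We may assume that the five cusps are distinct, that the first is $\infty$, and that $\xi_1<\xi_2<\xi_3<\xi_4$. Three of the six terms in \eqref{signs:eq} are then $s'_{12}$, $s'_{23}$ and $-s'_{13}$. They cannot all be equal, so the sum has absolute value at most $4$.
\end{proof}

\section{The Farey complex of the golden ring}\label{farey:sec}

We construct here the cycle of Theorem \ref{farey:teo}.

\subsection{The complex}
Each cusp is a fraction $p/q$ of coprime elements of $\calO$, which are unique up to a common unit. Two cusps $p/q$ and $r/s$ are \emph{adjacent} if $ps-qr$ is a unit. The \emph{Farey complex} $\calF$ is the simplicial complex whose simplices are the finite sets of pairwise adjacent cusps. The group $\PGL_2(\calO)$ acts on it.

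The neighbours of $\infty$ are the elements of $\calO$, and two of them are adjacent when their difference is a unit. So the simplices through $\infty$ are the exceptional sequences considered by Lenstra \cite{Lenstra}.

\begin{lemma}\label{transitive:lemma}
The group $\PGL_2(\calO)$ acts simply transitively on the ordered triangles of $\calF$.
\end{lemma}
\begin{proof}
Primitive vectors representing the first two vertices form a basis of $\calO^2$. Both coordinates of the third vertex in this basis are units, so after rescaling the basis they are $(1,1)$. Hence the triangle is an image of $(\infty,0,1)$. A projective transformation is determined by the images of three points.
\end{proof}

\subsection{The link of a triangle}
Consider the six units
$$u_1=-\varphi,\quad u_2=-\varphi^{-1},\quad u_3=\varphi^{-2},\quad u_4=\varphi^{-1},\quad u_5=\varphi,\quad u_6=\varphi^2,$$
with indices taken modulo $6$. They satisfy
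\begin{equation}\label{order:eq}
u_1<u_2<0<u_3<u_4<1<u_5<u_6,\qquad u_i'=u_{i+3}.
\end{equation}

\begin{lemma}\label{hexagon:lemma}
The link of the triangle $\{\infty,0,1\}$ in $\calF$ is the hexagon with consecutive vertices $u_1,\ldots,u_6$.
\end{lemma}
\begin{proof}
The vertices of the link are the $u\in\calO$ such that $u$ and $u-1$ are units. Let $\nu=\pm1$ be the norm of $u$ and $t$ its trace. The norm of $u-1$ is $\nu-t+1$, so $(\nu,t)$ is one of $(1,1)$, $(1,3)$, $(-1,-1)$, $(-1,1)$. The first pair has no real solution. The other three give exactly the six numbers $u_i$.

For $i=1,\ldots,6$ the differences $u_{i+1}-u_i$ are
$$1,\quad 1,\quad \varphi^{-3},\quad 1,\quad 1,\quad -\varphi^3,$$
which are units. The differences $u_{i+2}-u_i$ are
$$2,\quad 2\varphi^{-1},\quad 2\varphi^{-1},\quad 2,\quad -2\varphi,\quad -2\varphi,$$
and $u_{i+3}-u_i=\pm\sqrt5$. None of these is a unit.
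\end{proof}

By Lemma \ref{transitive:lemma}, the complex $\calF$ is $4$-dimensional, and each tetrahedron lies in exactly two $4$-simplices. We now check that the six simplices around a triangle are extremal and wind in a consistent direction.

\begin{lemma}\label{extremal:lemma}
We have $\Theta(\infty,0,1,u_i,u_{i+1})=\frac23$ for every $i$.
\end{lemma}
\begin{proof}
Take $(\xi_1,\ldots,\xi_4)=(0,1,u_i,u_{i+1})$. The six terms of \eqref{signs:eq} can be read off from \eqref{order:eq}:
$$
\begin{array}{c|cccccc}
i & s_{12}s'_{34} & -s_{13}s'_{24} & s_{14}s'_{23} & s_{23}s'_{14} & -s_{24}s'_{13} & s_{34}s'_{12}\\ \hline
1 & + & + & + & - & + & +\\
2 & + & + & + & - & + & +\\
3 & - & + & + & + & + & +\\
4 & + & + & - & + & + & +\\
5 & + & + & - & + & + & +\\
6 & + & + & + & + & + & -
\end{array}
$$
Every row adds up to $4$.
\end{proof}

\subsection{Proof of Theorem \ref{farey:teo}}
An element $g\in\PGL_2(\calO)$ preserves or reverses the orientations of the two boundary circles according to the signs of $\det g$ and $(\det g)'$. So it multiplies $\Theta$ on $\calC^5$ by a constant sign. By the three lemmas above, $\Theta=\pm\frac23$ on every $4$-simplex of $\calF$. We orient each of them so that $\Theta=\frac23$. These orientations are $\Lambda$-invariant. Let $z\in O_4(\calC)_\Lambda$ be the sum of their orbits.

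The tetrahedron $[\infty,0,1,u_i]$ has coefficient $+1$ in the boundary of $[\infty,0,1,u_i,u_{i+1}]$, and coefficient $-1$ in the boundary of $[\infty,0,1,u_{i-1},u_i]$. Every tetrahedron of $\calF$ is carried to one of this form by an element of $\PGL_2(\calO)$, which preserves all our orientations or reverses them all. Hence the two $4$-simplices containing any tetrahedron induce opposite orientations on it, and $z$ is a cycle.

It remains to count. An ordered triangle extends to an ordered $4$-simplex in $12$ ways, one for each oriented edge of the hexagon. The index of $\PSL_2(\calO)$ in $\PGL_2(\calO)$ is $|\calO^\times/(\calO^\times)^2|=4$. So $\Lambda$ has $48m$ orbits of ordered $4$-simplices, and $48m/5!$ orbits of unordered ones. By \eqref{siegel:eq},
$$|z|=\frac{2m}5=6\chi(N),\qquad \pi^2\Theta(z)=\pi^2\cdot\frac23\cdot\frac{2m}5=\vol(N).$$
This proves Theorem \ref{farey:teo}.

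\begin{rem}\label{edge:rem}
The edges of $\calF$ have infinite stabilizers: the edge $\{0,\infty\}$ is fixed by all diagonal matrices. So $\Lambda\backslash\calF$ is not an ideal triangulation of $N$ in the usual sense, and truncating its vertices does not produce $\Nbar$. This is the reason for the next section.
\end{rem}

\section{Lifting ideal cycles}\label{lift:sec}

\subsection{Fibres}
Choose representatives $\xi_1,\ldots,\xi_h$ of the $\Lambda$-orbits of cusps, and points $o_i\in H_{\xi_i}$. Let $V=\bigcup_i\Lambda o_i$. The group $\Lambda$ acts freely on $V$. The \emph{fibre} $V_\xi=V\cap H_\xi$ is a single $\Lambda_\xi$-orbit. Let $\varpi\colon V\to\calC$ be the map that sends $V_\xi$ to $\xi$, and put
$$B_*=\bigoplus_{\xi\in\calC}O_*(V_\xi)\subset O_*(V),\qquad R_*=O_*(V)/B_*.$$
A chain $y\in O_4(V)$ is a \emph{relative cycle modulo $\Lambda$} if it defines a cycle in $(R_4)_\Lambda$.

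\begin{lemma}\label{lift:lemma}
For every ideal cycle $z$ there is a relative cycle $y\in O_4(V)$ modulo $\Lambda$ such that $\varpi_*y$ represents $z$ and $|\varpi_*y|=|z|$.
\end{lemma}
\begin{proof}
Let $R'_*$ be the quotient of $O_*(\calC)$ by its degree zero part. The maps $O_*(V)\to O_*(\calC)$ and $B_*\to O_0(\calC)$ induce isomorphisms in homology. So the surjection $\varpi_*\colon R_*\to R'_*$ does too, and its kernel $Q_*$ is acyclic.

We claim that every $Q_p$ is projective. We have $Q_0=0$, and all the modules $R_p$ are free. For $p\geqslant2$ the module $R'_p$ is free, so the sequence
\begin{equation}\label{split:eq}
0\to Q_p\to R_p\to R'_p\to0
\end{equation}
splits. Consider now $p=1$. An element of $G$ that exchanges two cusps has order two, so $\Lambda$ contains no such element. The elements of $\Lambda$ fixing two given cusps are simultaneously diagonalizable over $K$, and their eigenvalues are units. Hence they form a subgroup of $\calO^\times/\{\pm1\}\cong\Z$. So $R'_1$ is a sum of permutation modules with trivial or infinite cyclic stabilizers. It has projective dimension at most one, and therefore $Q_1$ is projective.

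It follows that $Q_*$ is contractible, so $(Q_*)_\Lambda$ is acyclic. Moreover \eqref{split:eq} remains exact for $p\geqslant2$ after taking coinvariants. Choose $y_0\in(R_4)_\Lambda$ that maps to $z$. Then $\partial y_0$ is a cycle in $(Q_3)_\Lambda$, so $\partial y_0=\partial q$ for some $q\in(Q_4)_\Lambda$. The cycle $y_0-q$ maps to $z$, and we let $y\in O_4(V)$ represent it.

Finally, fix one simplex in each $\Lambda$-orbit of $4$-simplices on $\calC$. Translate each simplex of $y$ with non-zero image so that its image is one of these, up to sign. After this change $|\varpi_*y|=|z|$.
\end{proof}

\subsection{Collapsing}\label{collapse:sub}
The norm of $y$ may be much larger than that of $z$, but the excess disappears when we collapse fibres. Let $A\subset V$ be the finite set of vertices of $y$, and let $\gamma\in\Lambda$. We say that a map $f$ defined on $\gamma A$ \emph{collapses} $\gamma A$ if it is constant on $\gamma A\cap V_\xi$ for every $\xi$. In that case $f=\bar f\circ\varpi$ on $\gamma A$ for some map $\bar f$, and
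\begin{equation}\label{collapse:eq}
f_*(\gamma y)=\bar f_*(\gamma\,\varpi_*y),\qquad |f_*(\gamma y)|\leqslant|z|.
\end{equation}
For an arbitrary map $f$ we still have $|f_*(\gamma y)|\leqslant|y|$.

Let $\Lambda'$ be a normal subgroup of $\Lambda$ of finite index $k$, with coset representatives $\gamma_1,\ldots,\gamma_k$. The \emph{transfer}
$$y'=\gamma_1y+\ldots+\gamma_ky$$
is a relative cycle modulo $\Lambda'$. Let $w\in B_3$ be the sum of those terms of $\partial y'$ whose vertices lie in a single fibre. Modulo $\Lambda'$ we have $\partial y'=w$ and $\partial w=0$. The vertices of each simplex of $w$ lie in one of the sets $\gamma_jA\cap V_\xi$.

\section{Closed manifolds}\label{closed:sec}

Theorem \ref{main:teo} will follow from a statement that holds for all ideal cycles.

\begin{prop}\label{transport:prop}
Let $z$ be an ideal cycle on $N$. Then $d(z)=\pi^2\Theta(z)/\vol(N)$ is an integer. If $d(z)=1$, then every closed manifold $M=\Gamma\backslash X$ with $\Gamma<G$ satisfies
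$$\frac{\ifsv M}{\vol(M)}\leqslant\frac{|z|}{\vol(N)}.$$
\end{prop}

\subsection{Strategy of the proof}
We place a lift of $z$ in $X$ in a random position, and move each vertex to the nearest point of the orbit $\Gamma o$. A simplex with a very short edge then usually loses a vertex and vanishes. So we push the vertices of the lift far into the cusps, arranging that nearby vertices of the same fibre come close together.

Pushing alone does not achieve this. The geodesics towards a cusp contract only two of the three directions of a horosphere, and preserve the direction of the units. We therefore also round the coordinate in this third direction to a very coarse grid. The rounding has a second effect. The boundary of the lift can now be joined to infinity by simplices which all have a short edge, and their total cost is a convergent geometric series.

For the rest of the section we fix $M$, the cycle $z$, a lift $y$ as in Lemma \ref{lift:lemma}, and $\vare>0$.

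\subsection{Blocks}
Move a cusp $\xi$ to $\infty$ as in \eqref{stab:eq}. The \emph{level} of a point $v=(x_1+iy_1,x_2+iy_2)\in V_\xi$ is $s(v)=\log y_1$. It is well defined up to an additive constant on each fibre, and differences of levels are $\Lambda$-invariant. Let $\ell$ be the largest difference between the levels of two points of $A$ in the same fibre.

Let $\Lambda'$ consist of the elements of $\Lambda$ that are congruent to $\pm I$ modulo a large integer. If such an element fixes $\xi$, its eigenvalue $\epsilon$ on a primitive vector representing $\xi$ is congruent to $\pm1$. The element shifts the levels on $V_\xi$ by $\pm\log\epsilon^2$. So the shifts by $\Lambda'_\xi$ form a group $L_\xi\Z$, with $L_\xi>0$ because $\Lambda'$ has finite index. A fixed unit other than $\pm1$ is congruent to $\pm1$ modulo only finitely many integers. We can therefore choose the modulus so that, for every $\xi$,
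$$L_\xi>\ell\qquad\text{and}\qquad \vare L_\xi\geqslant|A|\,\ell.$$
We take $k$, $\gamma_j$, $y'$ and $w$ as in Subsection \ref{collapse:sub}, and put $N'=\Lambda'\backslash X$.

For one cusp $\xi$ in each $\Lambda'$-orbit, choose a number $\theta_\xi$. Cut $V_\xi$ into \emph{blocks}, according to which of the intervals
$$\big[\theta_\xi+nL_\xi,\ \theta_\xi+(n+1)L_\xi\big),\qquad n\in\Z,$$
contains the level. This partition is $\Lambda'_\xi$-invariant, so it extends to a $\Lambda'$-invariant partition of $V$. Each set $\gamma_jA\cap V_\xi$ meets at most two blocks. We call the index $j$ \emph{good} if each of these sets meets at most one.

If the $\theta_\xi$ are chosen uniformly modulo $L_\xi$, then a given index fails to be good with probability at most $|A|\ell/\min L_\xi\leqslant\vare$. We fix a choice for which at most $\vare k$ indices are not good.

Let $\delta(v)\in[0,L_\xi)$ be the distance from $s(v)$ to the lower end of its interval. For every integer $t\geqslant0$ define $p_t\colon V\to X$ by
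$$p_t(v)=\big(x_1+ie^{t-\delta(v)}y_1,\ x_2+ie^{t+\delta(v)}y_2\big).$$
This moves each coordinate of $v$ by a prescribed signed distance along the geodesic towards the corresponding coordinate of $\xi$. So $p_t$ does not depend on the chosen coordinates, and it is $\Lambda'$-equivariant.

\begin{lemma}\label{push:lemma}
Let $u,v\in V_\xi$.
\begin{enumerate}
\item The point $p_t(v)$ converges to $\xi$ in $\overline{\HH^2}\times\overline{\HH^2}$, and $d(p_t(v),p_{t+1}(v))=\sqrt2$.
\item The distance $d(p_t(u),p_t(v))$ is bounded independently of $t$.
\item If $u$ and $v$ lie in the same block, then $d(p_t(u),p_t(v))=O(e^{-t})$.
\end{enumerate}
\end{lemma}
\begin{proof}
The real parts of the coordinates of $p_t(v)$ do not depend on $t$, and the imaginary parts are constant multiples of $e^t$. This gives (1) and (2). The number $e^{-\delta(v)}y_1$ depends only on the block of $v$. The same is true of $e^{\delta(v)}y_2$, because $y_1y_2$ is constant on $V_\xi$. So in case (3) the points $p_t(u)$ and $p_t(v)$ have the same imaginary parts, and the estimate follows.
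\end{proof}

\subsection{Smearing}
Let $\Omega=G/\Lambda'$, with its invariant probability measure. Since $\Lambda'$ is irreducible, the action of $\Gamma$ on $\Omega$ is ergodic by Moore's theorem \cite[Theorem 2.2.6]{Zimmer}.

Let $r\colon X\to\Gamma o$ be a $\Gamma$-equivariant Borel map that sends each point to a nearest point of the orbit. It moves points by at most the diameter of $M$. For a finite chain $u\in O_p(X)$, define
$$S(u)(g\Lambda')=\sum_{\lambda\in\Lambda'}r_*(g\lambda u).$$
The sum is locally finite and equivariant, and its simplices have bounded diameter. The operator $S$ commutes with $\partial$, and $S(u)$ depends only on $u$ modulo $\Lambda'$.

Let $\mu$ be the invariant probability measure on $\Gamma\backslash G$, and put $\kappa=\vol(M)/\vol(N')$. We unfold the sum over $\Lambda'$ to an integral over $G$, and then fold the sum over the $\Gamma$-orbits of simplices. This gives
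\begin{equation}\label{smear:eq}
|S(u)|\leqslant\kappa\int_{\Gamma\backslash G}|r_*(gu)|\,d\mu(g),\qquad
\Theta(S(u))=\kappa\int_{\Gamma\backslash G}\Theta\big(r_*(gu)\big)\,d\mu(g),
\end{equation}
the second formula being for $p=4$. In particular $S(u)$ is a measured chain.

\begin{lemma}\label{short:lemma}
There is a constant $C$, depending only on $\Gamma$ and $o$, such that
$$\mu\{g: r(gx)\neq r(g\tilde x)\}\leqslant C\,d(x,\tilde x)$$
for all $x,\tilde x\in X$. So a simplex $\sigma$ with an edge of length $\eta$ satisfies $|S(\sigma)|\leqslant C\kappa\eta$.
\end{lemma}
\begin{proof}
The image of $gx$ in $M$ is uniformly distributed. If $r(gx)\neq r(g\tilde x)$, then $gx$ lies within distance $d(x,\tilde x)$ of the boundary of its Dirichlet domain. That boundary is compact and is contained in finitely many bisectors, which are smooth hypersurfaces. So its $\eta$-neighbourhood in the domain has volume $O(\eta)$. The second assertion follows from \eqref{smear:eq}, since a simplex with a repeated vertex is zero.
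\end{proof}

\subsection{Filling the cusps}
Let $\iota_0,\iota_1\colon V\to V\times\{0,1\}$ be the two inclusions. The modules $O_p(V)$ are free, and full simplices are acyclic. By the acyclic carrier theorem there is an equivariant map
$$P\colon O_p(V)\to O_{p+1}(V\times\{0,1\}),\qquad \partial P+P\partial=\iota_{1*}-\iota_{0*},$$
such that the vertices of $P(\sigma)$ lie in $\sigma\times\{0,1\}$ for every simplex $\sigma$. Define $q_t\colon V\times\{0,1\}\to X$ by $q_t(v,i)=p_{t+i}(v)$.

\begin{lemma}\label{cycle:lemma}
For every integer $T\geqslant0$, the series
$$c_T=S(p_{T*}y')+\sum_{t\geqslant T}S\big(q_{t*}P(w)\big)$$
defines a measured $4$-cycle, and $|c_T-S(p_{T*}y')|\to0$ as $T\to\infty$.
\end{lemma}
\begin{proof}
The chain $P(w)$ is finite. Each of its simplices has five vertices in $\sigma\times\{0,1\}$, where $\sigma$ is a simplex of $w$ and so meets at most two blocks. Hence two of these five vertices have the form $(u,i)$ and $(v,i)$, with $u$ and $v$ in the same block. Lemmas \ref{push:lemma} and \ref{short:lemma} give
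$$\big|S\big(q_{t*}P(w)\big)\big|=O(e^{-t}).$$
By Lemma \ref{push:lemma}, the simplices of $q_{t*}P(w)$ have diameter bounded independently of $t$. So all terms of the series are supported on the same finite set of $\Gamma$-orbits of simplices. The series converges in $L^1$ to a measured chain, and its tail tends to zero.

Modulo $\Lambda'$ we have
$$\partial\,p_{T*}y'=p_{T*}w,\qquad \partial\,q_{t*}P(w)=p_{t+1\,*}w-p_{t*}w.$$
So the boundaries of the partial sums are the chains $S(p_{t*}w)$. Every simplex of $w$ has two vertices in the same block, and therefore $|S(p_{t*}w)|\to0$. Thus $\partial c_T=0$.
\end{proof}

\subsection{Proof of Proposition \ref{transport:prop}}
Let $j$ be a good index. By Lemmas \ref{push:lemma} and \ref{short:lemma}, the map $v\mapsto r(gp_T(v))$ collapses $\gamma_jA$ for a set of $g$ whose measure tends to $1$ as $T\to\infty$. For such $g$, the chain $r_*(g\,p_{T*}\gamma_jy)$ has norm at most $|z|$, by \eqref{collapse:eq}.

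The value of $\Theta$ on this chain is unchanged if we apply $g^{-1}$. The resulting chain is obtained from $\gamma_j\varpi_*y$ by replacing each cusp $\xi$ with a point $g^{-1}r(gp_T(v))$, where $v\in\gamma_jA\cap V_\xi$. This point is at bounded distance from $p_T(v)$, so it converges to $\xi$, uniformly in $g$. The vertices of each simplex of $\varpi_*y$ are distinct in both coordinates. By continuity, the value of $\Theta$ converges uniformly to $\Theta(z)$.

For all other pairs $(j,g)$ we bound the norm of the chain, and the absolute value of $\Theta$ on it, by $|y|$. Note that $|\Theta(z)|\leqslant|z|\leqslant|y|$, and that $\kappa k=\vol(M)/\vol(N)$. From \eqref{smear:eq} and Lemma \ref{cycle:lemma} we obtain
\begin{align*}
\limsup_{T\to\infty}\ \frac{|c_T|}{\vol(M)}&\leqslant\frac{|z|+\vare|y|}{\vol(N)},\\
\limsup_{T\to\infty}\ \left|\frac{\pi^2\Theta(c_T)}{\vol(M)}-d(z)\right|&\leqslant\frac{2\pi^2\vare|y|}{\vol(N)}.
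\end{align*}
The number $\pi^2\Theta(c_T)/\vol(M)$ is an integer by Lemma \ref{measured:lemma}. The lift $y$ does not depend on $\vare$, and $\vare$ is arbitrary. So $d(z)$ is an integer, and it equals $\pi^2\Theta(c_T)/\vol(M)$ when $\vare$ is small and $T$ is large. If $d(z)=1$, then Lemma \ref{measured:lemma} gives $\ifsv M\leqslant|c_T|$. We conclude by letting $T\to\infty$ and then $\vare\to0$.

\subsection{Proof of Theorem \ref{main:teo}}
The group $G$ has finite index in the isometry group of $X$, and the three quantities in the statement are multiplicative under finite coverings. So we may assume that $\pi_1(M)<G$. The cycle of Theorem \ref{farey:teo} has $d(z)=1$, and Proposition \ref{transport:prop} gives
$$\ifsv M\leqslant 6\chi(N)\,\frac{\vol(M)}{\vol(N)}=6\chi(M).$$
Conversely, $\ifsv M\geqslant\|M\|=6\chi(M)$ by \eqref{chain:eq} and \cite{Bucher}.

\section{Finite coverings}\label{cover:sec}

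We now turn to Theorem \ref{stable:teo}. In this section $z$ is the cycle of Theorem \ref{farey:teo}, and $y$ is a lift given by Lemma \ref{lift:lemma}.

\subsection{Singular chains}\label{singular:sub}
Let $C_*(V)$ be the complex of ordered tuples of points of $V$. Consider the three pairs of complexes
$$\big(C_*(W),C_*(\partial W)\big),\qquad \Big(C_*(V),\bigoplus_\xi C_*(V_\xi)\Big),\qquad \big(O_*(V),B_*\big),$$
the first one being singular. In each pair the complex is a free resolution of $\Z$, the subcomplex is a free resolution of $\Z[\calC]$, and the quotient is free. Equivariant chain maps between such pairs that induce the identity on $\Z[\calC]$ therefore exist, and they are unique up to homotopy.

Let $\Lambda'<\Lambda$ have finite index, and put $\Nbar'=\Lambda'\backslash W$. We get a canonical isomorphism
$$H_4\big((R_*)_{\Lambda'}\big)\cong H_4(\Nbar',\partial\Nbar';\Z)\cong\Z,$$
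compatible with transfers. Every $\Lambda'$-equivariant map $V\to V$ that preserves each fibre induces the identity on this group.

Two of the comparison maps can be chosen so that they do not increase norms. First, choose an equivariant map $W\to V$ that sends $H_\xi$ to $V_\xi$, and apply it to the vertices of singular simplices. Second, fill the ordered tuples of $V$ with singular simplices of $W$, equivariantly and compatibly with faces, using simplices of $H_\xi$ for the tuples in $V_\xi$. This is possible by induction on the dimension, because $W$ and the $H_\xi$ are contractible.

\begin{lemma}\label{fundamental:lemma}
For one of the two orientations of $\Nbar$, the chain $y$ represents the fundamental class. Moreover $\|\Nbar,\partial\Nbar\|\geqslant6\chi(N)$.
\end{lemma}
\begin{proof}
Let $y_0$ represent the fundamental class, and let $z_0=\varpi_*y_0$. We have $[y]=n[y_0]$ for some integer $n$. Evaluating $\Theta\circ\varpi$ gives $1=d(z)=n\,d(z_0)$. By Proposition \ref{transport:prop} the number $d(z_0)$ is an integer, so $n=\pm1$.

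Choose the orientation so that $n=1$, and take a real relative fundamental cycle $c$ of $\Nbar$. The first comparison map, followed by $\varpi_*$, turns $c$ into a real ideal cycle that is homologous to $z$ and has norm at most $|c|$. By Lemma \ref{bound:lemma} we get $|c|\geqslant\frac32\Theta(z)=6\chi(N)$.
\end{proof}

\subsection{Collapsing in a covering}
We need an equivariant map $V\to V$ that collapses most translates of $A$. We send each point to the first element of a F{\o}lner set in a random order. This standard device is known in computer science as min-wise hashing \cite{Broder}.

\begin{prop}\label{cover:prop}
We have $\stab{\Nbar,\partial\Nbar}\leqslant|z|$.
\end{prop}
\begin{proof}
Fix $\vare>0$. For non-empty finite sets $F_i\subset\Lambda_{\xi_i}$, define
$$F(\gamma o_i)=\gamma F_i\,o_i,\qquad \gamma\in\Lambda.$$
The assignment $v\mapsto F(v)$ is equivariant, and $F(v)$ lies in the fibre of $v$. Two points of the same fibre have the form $u=\gamma o_i$ and $v=\gamma\lambda o_i$ with $\lambda\in\Lambda_{\xi_i}$, and then $|F(u)\triangle F(v)|=|F_i\triangle\lambda F_i|$. The groups $\Lambda_{\xi_i}$ are amenable. So we can choose the $F_i$ in such a way that
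\begin{equation}\label{folner:eq}
|F(u)\triangle F(v)|\leqslant\vare\,|F(u)\cup F(v)|
\end{equation}
whenever $u$ and $v$ lie in the same fibre and in the same translate of $A$.

Let $A^+$ be the union of the sets $F(v)$ for $v\in A\cup\{o_1,\ldots,o_h\}$. Since $\Lambda$ is residually finite, it has a normal subgroup $\Lambda'$ of finite index $k$ such that $A^+$ injects into the finite set $\Lambda'\backslash V$. By normality, all translates of $A^+$ inject as well.

Choose a total order on $\Lambda'\backslash V$ uniformly at random, and let $f(v)$ be the element of $F(v)$ with the smallest image. The map $f\colon V\to V$ is $\Lambda'$-equivariant and preserves each fibre. For $u,v$ as in \eqref{folner:eq}, we have $f(u)\neq f(v)$ only if the smallest element of $F(u)\cup F(v)$ lies in $F(u)\triangle F(v)$. This has probability at most $\vare$. So $f$ collapses each $\gamma_jA$ with probability at least $1-\vare|A|^2$. By \eqref{collapse:eq}, there is an order for which the transfer $y'$ satisfies
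$$|f_*y'|\leqslant k\big(|z|+\vare|A|^2|y|\big).$$

By Lemma \ref{fundamental:lemma} and Subsection \ref{singular:sub}, the chain $f_*y'$ represents the fundamental class of $\Nbar'$. Each of its simplices has its vertices in a translate of $A^+$, hence in distinct $\Lambda'$-orbits. On such simplices, listing the vertices in increasing order is a $\Lambda'$-equivariant chain map. It turns $f_*y'$ into an ordered relative cycle with the same norm and the same class. Applying the second comparison map, we get
$$\|\Nbar',\partial\Nbar'\|^\Z\leqslant k\big(|z|+\vare|A|^2|y|\big).$$
Now divide by $k$ and let $\vare\to0$.
\end{proof}

\subsection{Proof of Theorem \ref{stable:teo}}
Lemma \ref{fundamental:lemma} and Proposition \ref{cover:prop} give
$$6\chi(N)\leqslant\|\Nbar,\partial\Nbar\|\leqslant\stab{\Nbar,\partial\Nbar}\leqslant6\chi(N).$$
The components of $\partial\Nbar$ are aspherical and $\pi_1$-injective, with amenable fundamental groups. So $DN$ is aspherical, and $\chi(DN)=2\chi(N)$. Simplicial volume is additive under gluing along $\pi_1$-injective boundary components with amenable fundamental group \cite{Gro, BBFIPP}. Hence $\|DN\|=12\chi(N)$.

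A covering $\Nbar'\to\Nbar$ doubles to a covering $DN'\to DN$ of the same degree. An integral relative fundamental cycle of $\Nbar'$ doubles to a fundamental cycle of $DN'$ with at most twice the norm. Therefore $\stab{DN}\leqslant12\chi(N)$, and the proof is complete.

\section{Concluding remarks}\label{final:sec}

\subsection{Geometric four-manifolds}
Theorem \ref{main:teo} leaves only one aspherical geometry of dimension four undecided.

\begin{cor}
Let $M$ be a closed connected oriented aspherical geometric $4$-manifold that is not complex hyperbolic. Then $\ifsv M=\|M\|$ if and only if $M$ is not real hyperbolic.
\end{cor}
\begin{proof}
The real hyperbolic case is in \cite{FLPS}, and the case of $\HH^2\times\HH^2$ is Theorem \ref{main:teo}. In the remaining geometries, either $\pi_1(M)$ is amenable or $M$ is finitely covered by a product with a circle \cite[Chapters 7--9]{Hillman}. In both cases $\ifsv M=0$ \cite{FLPS, Schmidt}.
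\end{proof}

For complex hyperbolic surfaces we do not know which simplices are extremal, so we cannot carry out the test of \cite{FFM}.

\subsection{Finite coverings of closed manifolds}
The cycles constructed in Section \ref{closed:sec} use the action of $\Gamma$ on $G/\Lambda'$, which is far from being a finite action. For hyperbolic $3$-manifolds, every action can be approximated by finite ones, and this is how $\stab M$ is computed in \cite{FLPS}. We have no such approximation for cocompact lattices in $G$.

\begin{quest}\label{stable:quest}
Is $\stab{\Sigma_g\times\Sigma_h}=24(g-1)(h-1)$ for $g,h\geqslant2$?
\end{quest}

By Theorem \ref{main:teo}, a negative answer would give an aspherical manifold with residually finite fundamental group on which the second inequality in \eqref{chain:eq} is strict.

\end{document}
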